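# Completeness of the Bethe ansatz and the string hypothesis for the attractive Bose gas on a circle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Bethe ansatz for $N$ bosons on a circle with delta interaction is complete for every nonzero real coupling, including the attractive case. The eigenstates are in bijection with the polynomial solutions of Baxter's $TQ$ equation, and all these solutions are real and nondegenerate. We also prove that, at fixed $N$, the Bethe roots form strings with exponentially small deviations, uniformly over the whole spectrum. The completeness proof applies to arbitrary spin and statistics and to every affine Weyl group. For the latter we prove the conjectured orthogonality and Gaudin norm formula.

## 1. Introduction

### 1.1 The problem and previous work

The Lieb–Liniger Hamiltonian [LL]

$$H=-\sum_{j=1}^N\partial_j^2+2c\sum_{j<l}\delta(x_j-x_l)\tag{1}$$

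acts on symmetric functions on $(\mathbb R/L\mathbb Z)^N$. It is the $N$-particle sector of the quantum nonlinear Schrödinger model and the continuum limit of the $q$-boson chain.

Korff [Ko] studied Baxter's $Q$-operator for that chain. He used completeness of the Bethe ansatz to invert the operator and to identify the topological field theory it generates, and he asked for extensions to the continuum and to other boundary conditions. In the continuum, completeness itself was known only in part.

- **Repulsive bosons on the circle.** For $c>0$, Dorlas [Do] proved completeness and orthogonality, using the convex action of Yang and Yang. Korepin [Kr] proved Gaudin's norm formula.
- **Attractive bosons on the line.** Completeness is due to Oxford and to Heckman and Opdam [HO]; see also [PS].
- **Attractive bosons on the circle.** Here convexity fails, and the Bethe roots become complex and can collide. Completeness is listed as open in [vD1], and I know of no later solution. Small $N$ has been analysed [MS]. For general $N$ the string hypothesis is a standard working assumption [CC].
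- **Affine Weyl groups.** Emsiz [Em] proved completeness for positive couplings and stated orthogonality and a Gaudin norm formula as conjectures. Orthogonality is known for classical root systems [vDE]. The norm formula is known in type $A$ and in rank at most 3 [BDM]. Van Diejen [vD2] recently proved its lattice version in type $A$.
- **Particles with spin.** Bethe eigenfunctions were constructed for generic rapidities in [Ya, EOS2]. I know of no proof that they are complete.

### 1.2 The Bose gas

Let $N\ge2$ and $Q(u)=\prod_{j=1}^N(u-k_j)$. On $A=\{x_1>\dots>x_N>x_1-L\}$ put

$$\psi_Q(x)=\frac1{N!}\sum_{\sigma\in S_N}\prod_{j<l}\Big(1-\frac{ic}{k_{\sigma j}-k_{\sigma l}}\Big)\,e^{i\sum_jk_{\sigma j}x_j}.$$

This extends to an entire symmetric function of $k\in\mathbb C^N$, with $\psi_Q(0)=1$. Call a monic $Q\in\mathbb C[u]$ of degree $N$ a *Baxter polynomial* if

$$\frac{e^{iLu}Q(u-ic)+Q(u+ic)}{Q(u)}\quad\text{is entire.}\tag{2}$$

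When the roots are distinct, (2) is the system of Bethe equations

$$e^{iLk_j}=\prod_{l\ne j}\frac{k_j-k_l+ic}{k_j-k_l-ic}.$$

**Theorem 1.** Let $c\ne0$ be real.

**(a)** As $Q$ runs over the Baxter polynomials, the $\psi_Q$ extend to an orthogonal basis of eigenfunctions of (1), with eigenvalues $\sum k_j^2$.

**(b)** Every Baxter polynomial has real coefficients and is coprime to $Q(u\pm ic)$.

**(c)** Let $J(Q)$ be the Jacobian determinant, in coefficients, of the map sending $Q$ to the remainder of $1+e^{iLu}Q(u-ic)/Q(u+ic)$ modulo $Q$. For every Baxter polynomial,

$$\int_{[0,L]^N}|\psi_Q|^2dx=\frac{i^{-N^2}}{N!}\,J(Q)\prod_{j<l}\big((k_j-k_l)^2+c^2\big).$$

In particular $J(Q)\neq0$.

**(d)** Except for a countable set of negative $c$, all Baxter polynomials have distinct roots.

The exception in (d) is needed. For $N=2$ and $cL=-4$, the polynomial $(u-\pi/L)^2$ satisfies (2), so the ansatz with distinct roots misses an eigenstate.

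The continuum analogue of Korff's operator is $\mathbf Q(u)=\prod_j(u+i\partial_j)$, and $\mathbf Q(u)\psi_Q=Q(u)\psi_Q$. By Theorem 1 its coefficients define commuting self-adjoint operators. Their joint spectrum is simple and is exactly the solution set of (2).

**Theorem 2 (string hypothesis).** For each $N$ there are $\varepsilon_0,L_0>0$ with the following property. If $c<0$ and $|c|L\ge L_0$, the roots of every Baxter polynomial can be partitioned into strings

$$k_{a,j}=\lambda_a+i|c|\Big(\frac{n_a+1}2-j\Big)+\delta_{a,j},\qquad 1\le j\le n_a,$$

with $\lambda_a\in\mathbb R$ and $|\delta_{a,j}|\le|c|\,e^{-\varepsilon_0|c|L}$.

No bound on the energy and no separation of the centres $\lambda_a$ is assumed. The theorem concerns the shape of the roots at fixed $N$. It does not enumerate the states by Bethe–Takahashi quantum numbers.

### 1.3 Spin, boundaries and root systems

We use the framework of Gaudin and Gutkin–Sutherland, in the form given in [EOS2]. Let $R$ be a reduced crystallographic root system in $V=\mathbb R^n$, not necessarily spanning, with Weyl group $W$. Write $\xi_\alpha=\langle\alpha,\xi\rangle$. Let $Y\subset V$ be a full lattice with $L\alpha^\vee\in Y$ and $\langle\alpha,Y\rangle\subset L\mathbb Z$ for all $\alpha\in R$. Put $\Gamma=W\ltimes Y$.

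An *affine root* is a function $a(x)=\langle\alpha,x\rangle+rL$ with $r\in\mathbb Z$, written $\alpha+rL$. Its zero set is a *wall*, with reflection $s_a\in\Gamma$. The walls cut $V$ into *alcoves*. One of these is $A=\{0<\langle\alpha,x\rangle<L\text{ for all }\alpha>0\}$.

Fix real $\Gamma$-invariant couplings $c_a$ and a finite-dimensional unitary representation $(\rho,M)$ of $\Gamma$. The Hilbert space consists of the $f\in L^2_{\rm loc}(V;M)$ with $f(\gamma x)=\rho(\gamma)f(x)$, and $\|f\|^2$ is the mean of $|f|^2$ over $V/Y$. Define

$$H=-\Delta+2\sum_{\rm walls}c_a\,\delta(a(x))$$

by its quadratic form on $H^1$. By the trace inequality, $H$ is self-adjoint with compact resolvent. The main examples are these.

- Type $A_{N-1}$ with $Y=L\mathbb Z^N$ and trivial $\rho$ gives (1).
- Other representations of $S_N$ give the Gaudin–Yang model and all multicomponent Bose and Fermi gases.
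- If $Y$ is generated by the $L\alpha^\vee$ and $\rho$ is trivial, $H$ is the Robin Laplacian on $A$. Type $C$ gives bosons on an interval with two independent boundary couplings.

An eigenfunction $f$ has *rapidity* $k\in V_{\mathbb C}/W$ if $p(-i\partial)f=p(k)f$ on every alcove for all $W$-invariant polynomials $p$. Call $k$ *regular* if all $k_\alpha\ne0$. Call it *generic* if also $k_\alpha\ne\pm ic_a$ for all $a=\alpha+rL$.

**Theorem 3.**

**(a)** For all real couplings and all $\rho$, there is an orthonormal basis of eigenfunctions each of which has a rapidity. Eigenfunctions with different rapidities are orthogonal, and every rapidity satisfies $\bar k\in Wk$.

**(b)** On each alcove, an eigenfunction of rapidity $k$ is a sum of the plane waves $e^{i\langle wk,x\rangle}$ with polynomial coefficients. For generic $k$ it is a Bethe–Yang wave function: the coefficients are constants obeying Yang's relations (6)–(8).

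**(c)** If all $c_a>0$, every rapidity is real and regular.

**(d)** Replace each $c_a$ by $c_a+t$. For all but countably many real $t$, every rapidity is generic.

Thus nothing is lost in Yang's reduction of the problem with spin to a finite spin chain. We do not treat the subsequent diagonalisation of that chain.

For trivial $\rho$ put

$$C(\xi)=\prod_{\alpha>0}\Big(1-\frac{ic_\alpha}{\xi_\alpha}\Big),\qquad \psi_k(x)=\frac1{|W|}\sum_{w\in W}C(wk)e^{i\langle wk,x\rangle},$$

$$G(\xi)=1+\frac1L\sum_{\alpha>0}\sum_{r=0}^1\frac{c_{\alpha+rL}}{\xi_\alpha^2+c_{\alpha+rL}^2}\;\alpha\otimes\alpha .$$

**Theorem 4.** Let $M=\mathbb C$ be trivial and let the couplings be real. Each rapidity $k$ has multiplicity one, and its eigenfunction equals $\psi_k$ on $A$ up to a scalar. These functions form an orthogonal basis. For generic rapidities,

$$\|\psi_k\|^2=\frac{C(k)\,C(-k)\,\det G(k)}{|W|}.\tag{3}$$

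For positive couplings this proves both conjectures in [Em], where (3) is equation (11).

**Method.** The proofs in [Do, Em] follow solutions of the Bethe equations as the coupling varies. We start instead from an arbitrary eigenfunction. We show that it is smooth up to the corners of each alcove (§2) and that the higher charges $p(-i\partial)$ are symmetric (§3). Diagonalising the charges on each eigenspace then forces the Bethe form (§4).

## 2. Eigenfunctions are piecewise smooth

Let $\mathcal D$ be the space of functions that are smooth on each closed alcove and satisfy, on every wall $a=0$ with gradient $\alpha$,

$$[\partial_\alpha^{2r}f]=0,\qquad[\partial_\alpha^{2r+1}f]=2c_a\,\partial_\alpha^{2r}f\qquad(r\ge0).\tag{4}$$

Here $[\cdot]$ is the limit from the side $a>0$ minus the limit from the side $a<0$. Differential operators act on $\mathcal D$ alcove by alcove. Functions in $\mathcal D$ are continuous, hence locally Lipschitz. An invariant polynomial $p$ is a polynomial in $\xi_\alpha^2$ and the coordinates orthogonal to $\alpha$, so $p(-i\partial)$ preserves $\mathcal D$.

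**Local set-up.** Fix a point $z$ and take it as the origin. Let $U$ be a ball about $z$ that meets only the walls through $z$. Their gradients form a root system $R_z$ with Weyl group $W_z\subset W$, and we write $c_\alpha$ for their couplings. In local arguments we treat the components of $f$ separately, so $f$ is scalar. Put $s_\alpha f=f\circ s_\alpha$ and

$$D_v=\partial_v-\sum_{\alpha\in R_z^+}c_\alpha\frac{v_\alpha}{|\alpha|^2}\,\operatorname{sgn}(x_\alpha)\,s_\alpha\qquad(v\in V).$$

These Dunkl-type operators go back to Polychronakos and to Murakami and Wadati; see [EOS1]. A wall point is *simple* if it lies on only one wall.

**Lemma 5.** Suppose $f$ is smooth off the walls, is smooth from both sides at simple points, and satisfies (4) there. Then the same holds for $D_vf$.

*Proof.* Work near a simple point of $\alpha^\perp$. The terms of $D_vf$ with roots $\beta\ne\alpha$ are constant multiples of $s_\beta f$, which satisfies (4). Tangential derivatives also preserve (4).

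It remains to treat $F=\partial_\alpha f-c_\alpha\operatorname{sgn}(x_\alpha)s_\alpha f$. Since $\partial_\alpha^2$ preserves (4) and commutes with $f\mapsto F$, it suffices to check $r=0$. We have $[F]=[\partial_\alpha f]-2c_\alpha f=0$. On the wall, $F$ is the average of the two one-sided values of $\partial_\alpha f$. Finally,

$$\partial_\alpha F=\partial_\alpha^2f+c_\alpha\operatorname{sgn}(x_\alpha)\,s_\alpha\partial_\alpha f,$$

and its jump is $2c_\alpha F$. ∎

**Proposition 6.** Every eigenfunction of $H$ lies in $\mathcal D$.

*Proof.* Let $\mathcal S$ be the space of weak solutions of $Hf=Ef$ in $H^1_{\rm loc}(U)$. It is $W_z$-stable. Summing test functions over $\Gamma$ shows that it contains the components of every eigenfunction with eigenvalue $E$. Let $f\in\mathcal S$.

*Step 1.* Put $\varphi=\sum_{\alpha\in R_z^+}c_\alpha|x_\alpha|/|\alpha|^2$, so that $\Delta\varphi$ is the potential. Substituting $f=e^\varphi g$ in the weak equation gives

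$$-\Delta g=2\nabla\varphi\cdot\nabla g+(|\nabla\varphi|^2+E)g\in L^2_{\rm loc}.$$

Hence $g\in H^2_{\rm loc}$, and $\partial_vf-(\partial_v\varphi)f=e^\varphi\partial_vg\in H^1_{\rm loc}$.

*Step 2.* Apply Step 1 in a small ball about a simple point. Tangential derivatives of $f$ are then in $H^1_{\rm loc}$, and by translation invariance they are again weak solutions. By iteration, all tangential derivatives lie in $H^1_{\rm loc}$.

On each side of the wall, $\partial_\alpha^2f=-|\alpha|^2(E+\Delta_{\rm tan})f$. So $f$ is smooth from both sides. The weak equation gives (4) for $r=0$, and the last identity gives it for all $r$.

*Step 3.* In $U$ we have

$$D_vf=\big(\partial_vf-(\partial_v\varphi)f\big)+\sum_{\alpha\in R_z^+} c_\alpha\frac{v_\alpha}{|\alpha|^2}\operatorname{sgn}(x_\alpha)(f-s_\alpha f).$$

This lies in $H^1_{\rm loc}(U)$, because $f-s_\alpha f$ has zero trace on $\alpha^\perp$. It solves $-\Delta F=EF$ in each chamber. By Lemma 5 it is a weak solution away from the pairwise intersections of walls. These have codimension two, hence zero $H^1$-capacity. Therefore $D_vf\in\mathcal S$.

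*Step 4.* On a fixed chamber, $\partial_vf$ is a linear combination of $D_vf$ and the $s_\alpha f$. So it is the restriction of an element of $\mathcal S$. By induction, so is every derivative of $f$. Thus all derivatives of $f$ are square integrable on the chamber near $z$. Sobolev embedding gives smoothness up to the boundary. ∎

## 3. The higher charges are symmetric

**Lemma 7.** Let $f,g$ be of class $\mathcal D$ on $U$, with $f$ compactly supported. For every real invariant polynomial $p$,

$$\int (p(-i\partial)f)\,\bar g=\int f\,\overline{p(-i\partial)g}.$$

*Proof.* We use the graded Hecke algebra structure of [HO, EOS1]. By Lemma 5, $D_v$ preserves $\mathcal D$. It is skew-symmetric, since $f$ and $g$ are locally Lipschitz and $\operatorname{sgn}(x_\alpha)s_\alpha$ is skew. Also $wD_vw^{-1}=D_{wv}$ for $w\in W_z$. Put

$$X_v^\pm=D_v\pm\sum_{\alpha\in R_z^+}c_\alpha\frac{v_\alpha}{|\alpha|^2}s_\alpha .$$

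Then $(X_v^+)^*=-X_v^-$. Moreover $X_v^+f=\partial_vf$ on the positive chamber and $X_v^-f=\partial_vf$ on the negative chamber.

Write $X=X^+$. For a simple root $\alpha$ of $R_z$,

$$s_\alpha X_v=X_{s_\alpha v}s_\alpha+2c_\alpha v_\alpha/|\alpha|^2 .$$

So $s_\alpha$ commutes with $X_\alpha^2$ and with $X_v$ for $v\perp\alpha$, and it anticommutes with $[X_\alpha,X_v]$. The span of the commutators $[X_u,X_v]$ is therefore stable under conjugation by $W_z$. Each commutator produces functions vanishing on the positive chamber. Hence all commutators are zero.

The same relations now show that $p(-iX^+)$ commutes with $W_z$. It agrees with $p(-i\partial)$ on one chamber, hence on all of them. Using the opposite positive system, $p(-iX^-)=p(-i\partial)$ as well. Since $p(-iX^+)^*=p(-iX^-)$, the lemma follows. ∎

To globalise this we need cutoffs that preserve (4). Call a smooth function $\chi$ *flat* if $\partial_\alpha\chi=0$ near every wall with gradient $\alpha$. Multiplication by a flat function preserves $\mathcal D$.

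**Lemma 8.** There is a flat $\chi\ge0$, compactly supported in $U$, with $\chi(z)>0$.

*Proof.* We may assume $R_z\neq\emptyset$. Write $x=x'+x''$ with $x'\in\operatorname{span}R_z$ and $x''\perp R_z$. Let $\alpha_j$ be the simple roots and $e$ the half-sum of the positive roots. Let $\omega_j$ be the fundamental weights, rescaled so that $\langle\omega_j,e\rangle=1$. Then

$$\nu(x)=\max_{w\in W_z,\;j}\langle w\omega_j,x\rangle$$

is positive when $x'\ne0$.

We claim that if $\nu(x)>0$ and $x_\alpha=0$, every maximising $w\omega_j$ is orthogonal to $\alpha$. We may assume $x$ is dominant. Then $\omega_j$ is also a maximiser, so $\nu(x)e-x'=\sum_lt_l\alpha_l$ with $t_l\ge0$ and $t_j=0$. Pairing with $\alpha_j$ gives

$$\langle\alpha_j,x\rangle\ge\nu(x)\langle\alpha_j,e\rangle>0.$$

If $w\omega_j\ne\omega_j$, then $\omega_j-w\omega_j$ is a nonnegative combination of simple roots that involves $\alpha_j$, contradicting maximality. So $w\omega_j=\omega_j$. The root $\alpha$ is a combination of simple roots orthogonal to $x$, and $\alpha_j$ is not among them. This proves the claim.

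Take a smooth $\theta\ge0$ on $\mathbb R$ with small support, equal to 1 near 0. By the claim, $\theta(\nu(x))\,\theta(|x''|)$ is constant in the direction $\alpha$ near $\alpha^\perp$. Mollifying it on a small enough scale gives $\chi$. ∎

**Proposition 9.** For real invariant $p$, the operator $p(-i\partial)$ is symmetric on the equivariant functions in $\mathcal D$.

*Proof.* Choose finitely many cutoffs from Lemma 8 whose $Y$-translates have a positive sum, and divide each by that sum. This gives flat $\chi_j$ with $\sum_{j}\sum_{y\in Y}\chi_j(x+y)=1$. Write $P=p(-i\partial)$. Unfolding and Lemma 7 give

$$\int_{V/Y}(Pf,g)=\sum_j\int_V(P(\chi_jf),g)=\sum_j\int_V(\chi_jf,Pg)=\int_{V/Y}(f,Pg).\qquad∎$$

## 4. Proof of Theorem 3

### Part (a)

By Proposition 6 and Green's formula, $\ker(H-E)$ consists exactly of the equivariant $f\in\mathcal D$ with $-\Delta f=Ef$ on each alcove. So the commuting operators $p(-i\partial)$ preserve this finite-dimensional space. By Proposition 9 they have a joint orthonormal eigenbasis in it, and different joint eigenvalues give orthogonal functions.

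Every character of the algebra of invariants is evaluation at some $k\in V_{\mathbb C}/W$. Symmetry makes $p(k)$ real for real $p$, so $\bar k\in Wk$. ∎

### Part (b)

The following description also covers coinciding roots. Let $I_k\subset\mathbb C[\xi]$ be generated by the $p-p(k)$ with $p$ invariant, and put $\mathcal A_k=\mathbb C[\xi]/I_k$. This finite-dimensional algebra is a direct sum of local algebras, one for each point of $Wk$. Any function holomorphic near $Wk$ has an image in it. With $\Pi(\xi)=\prod_{\alpha>0}\xi_\alpha$, define on $\mathcal A_k$ the functional

$$\tau(F)=\frac1{|W|\,\Pi(\xi)}\sum_{w}\det(w)F(w\xi)\Big|_{\xi=k}.$$

The pairing $\tau(FF')$ is nondegenerate. To see this, represent $F\ne0$ by a polynomial of minimal degree. Its leading part is not in $I_0$. The coinvariant algebra $\mathcal A_0$ satisfies Poincaré duality with top class $\Pi$ [St]. So some homogeneous $F'$ multiplies that leading part to $\Pi$ modulo $I_0$, and then $\tau(FF')=1$.

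Let $f$ have rapidity $k$, and let $x_0$ lie in an alcove $B$. The map $q\mapsto q(-i\partial)f(x_0)$ factors through $\mathcal A_k$, and $f$ is analytic on $B$. Hence $f$ agrees on $B$ with the entire function

$$f_B(x)=\tau\big(m_B\,e^{i\langle\xi,x\rangle}\big)\tag{5}$$

for a unique $m_B\in\mathcal A_k\otimes M$. This is a sum of plane waves with polynomial coefficients, which are constant if $k$ is regular.

Let $B$ and $B'=s_aB$ be adjacent, with $a=\alpha+rL$ positive on $B$. Equivariance gives $f_{B'}=\rho(s_a)f_B\circ s_a$. Comparing normal derivatives of all orders on the wall, we see that (4) is equivalent to $(\partial_\alpha-c_a)f_B=(\partial_\alpha+c_a\rho(s_a))f_{B'}$. That is,

$$(\xi_\alpha+ic_a)\,m_B=(\xi_\alpha-ic_a\rho(s_a))\,m_{B'}.\tag{6}$$

Put $m=m_A$. Equivariance also gives

$$m_{s_\alpha A}(\xi)=-\rho(s_\alpha)\,m(s_\alpha\xi),\qquad m_{A+y}=e^{-i\langle\xi,y\rangle}\rho(y)\,m .$$

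For simple $\alpha$, the first identity and (6) give

$$(\xi_\alpha+ic_\alpha)\,m(\xi)=(ic_\alpha-\xi_\alpha\rho(s_\alpha))\,m(s_\alpha\xi).\tag{7}$$

Define $S_a(\xi)=(\xi_\alpha-ic_a\rho(s_a))/(\xi_\alpha+ic_a)$. For $y\in Y$, let $a_1,\dots,a_r$ be the walls crossed in order by a generic segment from $x\in A$ to $x+y$, oriented so that $\langle\nabla a_j,y\rangle>0$. The second identity and (6) give Yang's equations

$$m=Z_y\,m,\qquad Z_y(\xi)=e^{i\langle\xi,y\rangle}\rho(y)^{-1}S_{a_r}(\xi)\cdots S_{a_1}(\xi).\tag{8}$$

They hold in each local component of $\mathcal A_k$ where the denominators do not vanish. ∎

### Part (c)

The matrix $S_a$ equals 1 where $\rho(s_a)=-1$, and equals $(\xi_\alpha-ic_a)/(\xi_\alpha+ic_a)$ where $\rho(s_a)=1$. For $c_a>0$ it is a contraction when $\operatorname{Im}\xi_\alpha\ge0$, and unitary when $\xi$ is real.

*Reality.* Choose $k$ in its orbit so that the component of $m$ at $k$ is nonzero. Suppose $\operatorname{Im}k\ne0$, and take $y\in Y$ with direction close to $\operatorname{Im}k$. Then $\langle\operatorname{Im}k,y\rangle>0$ and all $\langle\nabla a_j,\operatorname{Im}k\rangle\ge0$. So $\|Z_y(k)\|<1$, and $1-Z_y$ is invertible in the component at $k$. This contradicts (8).

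*Regularity.* This is a matrix version of the Pauli principle of Izergin and Korepin [IK]. Since $k$ is real, (7) relates all components of $m$ invertibly. So we may take $k$ dominant. Its stabiliser $W_k$ is generated by simple reflections, and the local algebra at $k$ is the coinvariant algebra of $W_k$ in the variable $\xi-k$.

For these reflections, (7) reads $m(\xi)=(1+O(\xi_\alpha))\,m(s_\alpha\xi)$. So the lowest homogeneous part of $m$ is $W_k$-invariant. The only invariants in a coinvariant algebra are constants, so $m_0=m(k)\ne0$.

Suppose $k_\alpha=0$, and put $y=L\alpha^\vee$. Invariant polynomials satisfy $\partial_yp(k)=0$, so we may differentiate (8) at $k$ in the direction $y$. This gives

$$Z_ym_0=m_0,\qquad(1-Z_y)\,\partial_ym=(\partial_yZ_y)\,m_0 .$$

Since $Z_y(k)$ is unitary, pairing with $m_0$ gives $(Z_y^{-1}\partial_yZ_y\,m_0,m_0)=0$. But for $a=a_j$ with gradient $\beta$,

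$$-iS_a^{-1}\partial_yS_a=\frac{c_a\langle\beta,y\rangle}{k_\beta^2+c_a^2}\,\big(1+\rho(s_a)\big)\ge0.$$

Hence $-iZ_y^{-1}\partial_yZ_y\ge|y|^2>0$, a contradiction. ∎

### Part (d)

**Lemma 10.** For the couplings $c_a+t$ there is an orthonormal eigenbasis $f_j(t)$, real-analytic in $t\in\mathbb R$, with rapidities $k^j(t)$ such that $p(k^j(t))$ is real-analytic for every invariant $p$.

*Proof.* The operators $H(t)$ form a self-adjoint holomorphic family of type (B) with compact resolvent. Such a family has eigenvalues and a complete orthonormal system of eigenvectors that are analytic on $\mathbb R$ [Ka, Ch. VII, Theorem 3.9 and Remark 4.22].

Let $f_1,\dots,f_d$ be the eigenvectors that share one eigenvalue function. For $t$ outside a countable set they span a full eigenspace. For such $t$,

$$p(-i\partial)f_j(t)=\sum_lT^p_{jl}(t)f_l(t).$$

Given $t_0$, pair this identity with $d$ test functions supported in $A$ and dual to the $f_l(t_0)$, and move the derivatives onto the test functions. This shows that $T^p$ extends analytically near $t_0$. By continuity the identity holds for all $t$.

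For real generators $p$ of the invariants, the $T^p(t)$ are commuting analytic Hermitian matrices. By Rellich's theorem the first has an analytic orthonormal eigenbasis. The others preserve the blocks belonging to its distinct eigenvalue functions, so we can continue inductively. ∎

By part (a), every rapidity at every $t$ lies on one of these *branches*. On each branch the function

$$\prod_{\alpha\in R}\Big(k_\alpha\prod_{r=0}^1\big(k_\alpha^2+(c_{\alpha+rL}+t)^2\big)\Big)$$

is analytic in $t$. By (c) it is nonzero for large $t$. Since $c_{\alpha+rL}$ has period two in $r$, the rapidity is generic exactly where this function is nonzero. So each branch is generic outside a discrete set of $t$. There are countably many branches, which proves (d). ∎

## 5. Proof of Theorem 4

**Multiplicity one.** Put $b(\xi)=\prod_{\alpha>0}(\xi_\alpha-ic_\alpha)$. Then $\psi_k(x)=\tau(b\,e^{i\langle\xi,x\rangle})$ and $\tau(b)=1$.

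For trivial $\rho$, equation (7) says that $(\xi_\alpha+ic_\alpha)m$ is $s_\alpha$-invariant for each simple $\alpha$. The element $b$ has this property. So it suffices to show that (7) and $\tau(m)=0$ force $m=0$.

Put $\ell(q)=\tau(mq)$. Then $\ell((\xi_\alpha+ic_\alpha)q_1)=0$ for every $s_\alpha$-invariant $q_1$. For any polynomial $q$ we have $q-s_\alpha q=\xi_\alpha q_1$, with $q_1$ invariant under $s_\alpha$ and of lower degree. Hence

$$\ell(q)-\ell(s_\alpha q)=-ic_\alpha\,\ell(q_1).$$

If $\ell$ vanishes in degrees below $d$, it is therefore $W$-invariant in degree $d$. It kills invariants, since $\ell(p)=p(k)\ell(1)=0$. So it vanishes in degree $d$. By induction $\ell=0$, and thus $m=0$. With Theorem 3(a), this proves the first two assertions.

**The norm for positive couplings.** We use Poisson summation over the Bethe roots, as van Diejen [vD2] does for the lattice model of type $A$. We combine it with a vanishing argument in the spirit of Tracy and Widom [TW].

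For an alcove $B$, let $S_B=\prod S_a$, the product over the affine roots that are negative on $A$ and positive on $B$. From $S_aS_{-a}=1$ and the invariance of the couplings we get

$$S_{B+y}=S_{A+y}S_B,\qquad S_{wB}(\xi)=S_{wA}(\xi)S_B(w^{-1}\xi),\qquad S_{wA}(\xi)\,b(\xi)=\det(w)\,b(w^{-1}\xi).$$

Also $Z_y=e^{i\langle\xi,y\rangle}S_{A+y}$ and $Z_y(w\xi)=Z_{w^{-1}y}(\xi)$.

Let $\mathcal B$ be the $W$-stable set of real $\xi$ with $Z_y(\xi)=1$ for all $y\in Y$. By (8) and Theorem 3(c), every rapidity is a regular point of $\mathcal B$. Conversely, at a regular point of $\mathcal B$ the amplitudes $m_B=S_Bb$ satisfy (6), and the identities above make (5) $\Gamma$-invariant. So every such point is a rapidity.

A segment with displacement $y$ crosses $|\langle\alpha,y\rangle|/L$ walls parallel to $\alpha^\perp$. Their couplings alternate between $c_\alpha$ and $c_{\alpha+L}$, and these agree if that number is odd. Since $(t-ic)/(t+ic)=-e^{2i\arctan(t/c)}$, we obtain $Z_y(\xi)=e^{i\langle\Phi(\xi),y\rangle}$, where

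$$\Phi(\xi)=\xi+\frac1L\sum_{\alpha>0}\Big(\pi+\sum_{r=0}^1\arctan\frac{\xi_\alpha}{c_{\alpha+rL}}\Big)\alpha .$$

Here $\Phi'=G\ge1$, and $\Phi-\mathrm{id}$ is bounded together with all its derivatives. So $\Phi$ is a diffeomorphism preserving Schwartz space. Put $v=\operatorname{vol}(V/Y)$. For Schwartz $F$, Poisson summation in the variable $\Phi(\xi)$ gives

$$\frac1v\sum_{\xi\in\mathcal B}\frac{F(\xi)}{\det G(\xi)}=\sum_{y\in Y}\int_V F(\xi)Z_y(\xi)\,\frac{d\xi}{(2\pi)^n}.\tag{9}$$

Take $x\in A$ and $h\in C_c^\infty(A)$, with $\hat h(\xi)=\int h(x')e^{-i\langle\xi,x'\rangle}dx'$. Put

$$F(\xi)=\hat h(\xi)\sum_wS_{wA}(\xi)e^{i\langle\xi,wx\rangle}=|W|\,\hat h(\xi)\,\frac{\psi_\xi(x)}{C(\xi)} .$$

This vanishes at non-regular $\xi$. The right side of (9) becomes $\sum_{\gamma\in\Gamma}I_\gamma$, where

$$I_\gamma=\int\hat h(\xi)\,S_{\gamma A}(\xi)\,e^{i\langle\xi,\gamma x\rangle}\frac{d\xi}{(2\pi)^n}.$$

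We claim that $I_\gamma=h(\gamma x)$. This is clear if $\gamma A=A$. Otherwise use

$$S_a(\xi)=1-2c_a\int_0^\infty e^{-c_as}e^{is\langle\nabla a,\xi\rangle}ds .$$

It expresses $I_\gamma$ as an integral of values of $h$ at points $x'=\gamma x+\sum_at_a\nabla a$. Here all $t_a\ge0$, and each $a$ is negative on $A$ and positive on $\gamma A$. If such an $x'$ lay in $A$, then

$$|x'-\gamma x|^2=\sum_at_a\big(a(x')-a(\gamma x)\big)\le0 .$$

This would give $\gamma x\in A$, which is false. So $I_\gamma=0=h(\gamma x)$.

We have obtained the uniformly convergent expansion

$$\sum_\gamma h(\gamma x)=\frac{|W|}v\sum_{\xi\in\mathcal B\text{ regular}}\frac{\hat h(\xi)\,\psi_\xi(x)}{C(\xi)\det G(\xi)}.$$

Take the inner product with an eigenfunction $\psi_k$, and put $\Sigma=\sum_w\hat h(wk)/C(wk)$. The left side gives

$$\frac{|W|}v\int_Ah\,\overline{\psi_k}=\frac{|C(k)|^2\,\Sigma}{v}.$$

By orthogonality, the right side gives $|W|\,\|\psi_k\|^2\,\Sigma/(v\det G(k))$. Choosing $h$ with $\Sigma\ne0$ proves (3).

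**All real couplings.** Consider a branch from Lemma 10. The function $\psi_k$ is entire in the couplings and in the invariants of $k$, so the left side of (3) is analytic in $t$. The right side is a $W$-invariant rational function, so it is meromorphic in $t$ and finite at generic points. The two sides agree for large $t$, hence at every generic point of the branch. ∎

## 6. Proof of Theorem 1

**(a)** By Theorem 4, we need only show that $k$ is a rapidity exactly when $Q$ satisfies (2).

The stabiliser of $A$ in $\Gamma$ is generated by $\kappa(x)=(x_N+L,x_1,\dots,x_{N-1})$, which permutes the facets of $A$ cyclically. By (7), $\psi_Q$ satisfies the boundary conditions on the facets $x_j=x_{j+1}$. So it extends to an eigenfunction if and only if $\psi_Q\circ\kappa=\psi_Q$. By the uniqueness in (5), this means

$$(-1)^{N-1}e^{iL\xi_N}\,b(\xi_N,\xi_1,\dots,\xi_{N-1})=b(\xi)\quad\text{in }\mathcal A_k .$$

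In $\mathcal A_k$ we have $\prod_j(u-\xi_j)=Q(u)$. Put

$$b'=\prod_{j<l<N}(\xi_j-\xi_l-ic),\qquad \Theta(u)=e^{iLu}Q(u-ic)+Q(u+ic).$$

Since $c\ne0$, the condition becomes $b'\,\Theta(\xi_N)=0$.

If (2) holds, this is true because $Q(\xi_N)=0$. For the converse, note that every entire $F$ satisfies

$$\tau\big(b'F(\xi_N)\big)=\frac{(-1)^{N-1}}{2\pi iN}\oint\frac{F(u)}{Q(u)}\,du,$$

with the contour enclosing all roots. For distinct roots this follows by summing first over $S_{N-1}$, and in general it follows by continuity. Taking $F=u^r\Theta$ for all $r\ge0$ shows that $\Theta/Q$ has no poles.

**(b)** Reality is the statement $\bar k\in Wk$. If $Q(u)=Q(u+ic)=0$, then (2) gives $Q(u-ic)=0$. Repeating this produces infinitely many roots, which is impossible.

**(c)** First suppose the roots are distinct. Use the values at $k_1,\dots,k_N$ as coordinates on polynomials of degree less than $N$. A variation $\delta k$ changes $Q$ by the polynomial with values $-Q'(k_j)\,\delta k_j$. Differentiating the Bethe equations shows that it changes the remainder by the polynomial with values $-iL\,(G(k)\delta k)_j$. Hence

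$$J(Q)=\frac{(iL)^N\det G(k)}{\prod_jQ'(k_j)}=\frac{i^{N^2}L^N\det G(k)}{\prod_{j<l}(k_j-k_l)^2}.$$

So (c) follows from (3). A Baxter polynomial with multiple roots is a limit, along its branch, of Baxter polynomials with distinct roots. By (b), both sides of the formula are continuous along the branch.

**(d)** This follows from Theorem 3(c) and (d). ∎

## 7. Proof of Theorem 2

Rescale so that $c=-1$. Then $Q(u)$ divides $e^{iLu}Q(u+i)+Q(u-i)$. Throughout, $L$ is large, and all implied constants depend only on $N$.

### Step 1. Clusters and runs

Put $K=2^{3N^2}$ and $\varepsilon=1/(32N^2K)$. There are at most $3N^2$ numbers of the form $|k_j-k_l-is|$ with $s\in\{0,\pm1\}$. The intervals $(\eta^2,\eta]$ with $\eta=\exp(-2^r\varepsilon L)$ and $0\le r\le3N^2$ are disjoint, so one of them contains none of these numbers. Fix that $\eta$. It satisfies

$$e^{-K\varepsilon L}\le\eta\le e^{-\varepsilon L}.$$

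Join $j$ and $l$ if one of their three numbers is at most $\eta^2$. Call the connected components *clusters*. In a cluster $\mathcal C$ we can choose points $z_j$, all congruent modulo $i\mathbb Z$, with $|k_j-z_j|\le N\eta^2$. Put

$$P(u)=\prod_{j\in\mathcal C}(u-k_j),\qquad P_0(u)=\prod_{j\in\mathcal C}(u-z_j).$$

For each $h\ge1$, split the set of roots of $P_0$ of multiplicity at least $h$ into maximal progressions with difference $i$. Call these *runs*; they are Zelevinsky's unlinked segments. Together the runs partition the multiset $\{z_j\}$. We must show that their centres are nearly real.

### Step 2. Every run has centre $\lambda$ with $|\operatorname{Im}\lambda|\le1/8$

Write the run as $\zeta_j=\zeta_0+ij$ for $1\le j\le n$. For $0\le j\le n+1$, let $\mu_j$ be the multiplicity of $\zeta_0+ij$ in $P_0$. By maximality,

$$\mu_0,\ \mu_{n+1}<\min(\mu_1,\dots,\mu_n).\tag{10}$$

Write $Q=P\tilde P$ and $g(u)=e^{iLu}\tilde P(u+i)/\tilde P(u-i)$. On the discs $|u-\zeta_j|\le\eta/2$, the points $u$ and $u\pm i$ are at distance at least $\eta/4$ from the roots of $\tilde P$. So on these discs $P(u)$ divides $g(u)P(u+i)+P(u-i)$, and

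$$(\eta/9)^N\le|g(u)e^{-iLu}|\le(9/\eta)^N.\tag{11}$$

Let $u_j$ range over the $j$-th disc. Let $P_u(t)$ be the polynomial quotient of $P(t)$ by $\prod_{j=1}^n(t-u_j)$, and put

$$R^\pm(u)=\prod_{j=1}^nP_u(u_j\pm i).$$

Work with holomorphic functions on the polydisc, modulo $P(u_1),\dots,P(u_n)$. By Lagrange interpolation, the remainder of the division vanishes in this quotient ring. Hence

$$\prod_jP(u_j\pm i)\equiv R^\pm\prod_{j,l}(u_j-u_l\pm i).$$

The left sides are invertible by Theorem 1(b). The two double products differ by the sign $(-1)^n$. Multiply the $n$ congruences $g(u_j)P(u_j+i)\equiv-P(u_j-i)$ and cancel the double products. This gives $R^+\prod_jg(u_j)\equiv R^-$. So for every polynomial $F$,

$$\oint\frac{R^+F}{\prod_jP(u_j)}\,du=\oint\frac{R^-F}{\prod_jg(u_j)P(u_j)}\,du,\tag{12}$$

where the contours are $|u_j-\zeta_j|=\eta/2$.

*Claim.* If $P$ is replaced by $P_0$, the left side of (12) is nonzero for some monomial $F$ in the variables $v_j=u_j-\zeta_j$.

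The residue pairing on $\mathbb C[v]/(v_1^{\mu_1},\dots,v_n^{\mu_n})$ is nondegenerate. So we must show that $R^+\ne0$ in this ring. The $j$-th factor of $R^+$ is the sum of the residues in $t$ of

$$\frac{P_0(t)}{(t-u_j-i)\prod_l(t-u_l)} .$$

The residues at $u_l$ with $l\ne j+1$ vanish in the ring. For $j=n$, the remaining residue is a unit times $v_n^{\mu_{n+1}}$.

For $j<n$, the two remaining poles are $\zeta_{j+1}+v_j$ and $\zeta_{j+1}+v_{j+1}$. Their residues add up to the divided difference, at $v_j$ and $v_{j+1}$, of $v^{\mu_{j+1}}$ times a nonvanishing holomorphic function. By the Leibniz rule and $v_{j+1}^{\mu_{j+1}}=0$, this is a unit times the divided difference of $v^{\mu_{j+1}}$. Therefore

$$R^+=\text{unit}\cdot v_n^{\mu_{n+1}}\prod_{j=1}^{n-1}\ \sum_{d=0}^{\mu_{j+1}-1}v_j^{\,d}\,v_{j+1}^{\,\mu_{j+1}-1-d}.$$

The polynomial after the unit has nonnegative coefficients. By (10) we may take $d=\mu_{n+1}$ in every factor. This produces the monomial $v_1^{\mu_{n+1}}\prod_{j\ge2}v_j^{\mu_j-1}$, which is nonzero by (10). The claim follows.

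Up to translation there are only finitely many possibilities for $P_0$ and the run. On the left of (12) we may enlarge the contours to radius $1/4$, and the integral is then continuous in the roots of $P$. So, with $F$ from the claim, its modulus is bounded below by a positive constant.

On the right of (12), use (11) and $|P(u_j)|\ge(\eta/4)^N$. That side is

$$O\big(\eta^{-2N^2}\exp(nL\operatorname{Im}\lambda+NL\eta)\big).$$

Taking logarithms gives

$$n\operatorname{Im}\lambda\ge-2N^2K\varepsilon-N\eta-O(1/L)\ge-\tfrac18 .$$

The same argument with $R^+$ and $R^-$ exchanged, using $\mu_0$ in place of $\mu_{n+1}$, gives the upper bound.

### Step 3. The centres are exponentially close to real

The centres of two runs in one cluster differ by an element of $\frac i2\mathbb Z$. By Step 2 they coincide. So the $z_j$ of a cluster $\mathcal C$ are symmetric about one centre $\lambda_{\mathcal C}$.

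Every root, simple or not, satisfies $e^{iLk_j}=-Q(k_j-i)/Q(k_j+i)$. Multiply over $j\in\mathcal C$. The factors internal to $\mathcal C$ cancel with the signs. In the other factors the numerators and denominators exceed $\eta$ in modulus. Therefore

$$\exp\Big(iL\sum_{j\in\mathcal C}k_j\Big)=(1+O(\eta))\prod_{j\in\mathcal C,\ l\notin\mathcal C}\frac{z_j-z_l-i}{z_j-z_l+i}.\tag{13}$$

Fix another cluster $\mathcal C'$ and put $x=\lambda_{\mathcal C}-\lambda_{\mathcal C'}$. The differences $z_j-z_l$ are the numbers $x+id$, where $d$ runs over a multiset in $\frac12\mathbb Z$ that is symmetric under $d\mapsto-d$. So $\mathcal C'$ contributes

$$\prod_d\frac{x+i(d-1)}{x-i(d-1)} .$$

Factors with $d=1$ equal 1. In the others $|d-1|\ge\frac12$, while $|\operatorname{Im}x|\le\frac14$. So the logarithm of the modulus of each factor is at most $8|\operatorname{Im}x|$ in absolute value.

Choose $\mathcal C$ to maximise $y=|\operatorname{Im}\lambda_{\mathcal C}|$, and take moduli in (13). We get

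$$Ly\le16N^2y+O(\eta)+O(L\eta^2).$$

Hence $y=O(\eta)$. Replacing each centre by its real part turns the runs into exact strings with real centres. The roots deviate from these strings by $O(\eta)=O(e^{-\varepsilon L})$. This proves Theorem 2 with $\varepsilon_0=\varepsilon/2$. ∎

## References

- [BDM] M. D. Bustamante, J. F. van Diejen, A. C. de la Maza, *Norm formulae for the Bethe Ansatz on root systems of small rank*, J. Phys. A 41 (2008) 025202.
- [CC] P. Calabrese, J.-S. Caux, *Dynamics of the attractive 1D Bose gas: analytical treatment from integrability*, J. Stat. Mech. (2007) P08032.
- [Do] T. C. Dorlas, *Orthogonality and completeness of the Bethe Ansatz eigenstates of the nonlinear Schroedinger model*, Comm. Math. Phys. 154 (1993) 347.
- [Em] E. Emsiz, *Completeness of the Bethe ansatz on Weyl alcoves*, arXiv:1009.4487.
- [EOS1] E. Emsiz, E. M. Opdam, J. V. Stokman, *Periodic integrable systems with delta-potentials*, Comm. Math. Phys. 264 (2006) 191.
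- [EOS2] E. Emsiz, E. M. Opdam, J. V. Stokman, *Trigonometric Cherednik algebra at critical level and quantum many-body problems*, arXiv:0804.0046.
- [HO] G. J. Heckman, E. M. Opdam, *Yang's system of particles and Hecke algebras*, Ann. of Math. 145 (1997) 139.
- [IK] A. G. Izergin, V. E. Korepin, *The Pauli principle for one-dimensional bosons and the algebraic Bethe ansatz*, Lett. Math. Phys. 6 (1982) 283.
- [Ka] T. Kato, *Perturbation Theory for Linear Operators*, 2nd ed., Springer, 1976.
- [Ko] C. Korff, *From quantum Bäcklund transforms to topological quantum field theory*, J. Phys. A 49 (2016) 104001.
- [Kr] V. E. Korepin, *Calculation of norms of Bethe wave functions*, Comm. Math. Phys. 86 (1982) 391.
- [LL] E. H. Lieb, W. Liniger, *Exact analysis of an interacting Bose gas I*, Phys. Rev. 130 (1963) 1605.
- [MS] J. G. Muga, R. F. Snider, *Solvable three-boson model with attractive δ-function interactions*, Phys. Rev. A 57 (1998) 3317.
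- [PS] S. Prolhac, H. Spohn, *The propagator of the attractive delta-Bose gas in one dimension*, J. Math. Phys. 52 (2011) 122106.
- [St] R. Steinberg, *Differential equations invariant under finite reflection groups*, Trans. Amer. Math. Soc. 112 (1964) 392.
- [TW] C. A. Tracy, H. Widom, *The dynamics of the one-dimensional delta-function Bose gas*, J. Phys. A 41 (2008) 485204.
- [vD1] J. F. van Diejen, *Diagonalization of an integrable discretization of the repulsive delta Bose gas on the circle*, arXiv:math-ph/0604029.
- [vD2] J. F. van Diejen, *Gaudin's determinantal norm formula and Hall–Littlewood polynomials*, arXiv:2611.30987.
- [vDE] J. F. van Diejen, E. Emsiz, *Orthogonality of Bethe Ansatz eigenfunctions for the Laplacian on a hyperoctahedral Weyl alcove*, arXiv:1602.02152.
- [Ya] C. N. Yang, *Some exact results for the many-body problem in one dimension with repulsive delta-function interaction*, Phys. Rev. Lett. 19 (1967) 1312.
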